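\documentclass[aps,pre,onecolumn,notitlepage]{revtex4-1}
\usepackage{amsmath,amssymb}
\newcommand{\la}{\langle\!\langle}
\newcommand{\ra}{\rangle\!\rangle}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}

\begin{document}

\title{Phase slips and superdiffusion in the low temperature regime of the
discrete nonlinear Schr\"odinger chain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the defocusing discrete nonlinear Schr\"odinger chain (DNLS) at low
temperature $T$ has anomalous transport up to times that are exponentially long in $1/T$.
The dynamics is purely Hamiltonian, the chain is infinite, and no assumption about chaos
or hydrodynamics is made. We show that (i) phase slips occur at the rate
$e^{-[\Delta+o(1)]/T}$, where $\Delta$ is the least energy of a discrete dark soliton,
(ii) from a power of $1/T$ up to nearly $e^{\Delta/2T}$, the running maximum of the summed
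Green--Kubo coefficients of mass, heat and phase difference is at least
$t^{1/4-\varepsilon}$, after the Euler currents have been subtracted, and (iii) heat
transport is ballistic for $t\ll T^{-1/2}$. For the parameters of earlier simulations we
obtain $6.19<\Delta<6.26$, to be compared with the fitted activation energy $6.34$. The
proof of (ii) also applies to Fermi--Pasta--Ulam--Tsingou chains, where it holds at every
temperature and has no upper limit on the time.
\end{abstract}

\maketitle

\section{Introduction}

The discrete nonlinear Schr\"odinger chain (DNLS) is a basic model for arrays of optical
waveguides and for condensates in optical lattices \cite{Kevrekidis}. It has Gibbs states
at all positive temperatures \cite{Rasmussen}. Mass and energy are conserved, and at high
temperature simulations find that both diffuse \cite{Iubini}.

The picture changes on cooling. Sound peaks appear, and they broaden with the
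Kardar--Parisi--Zhang (KPZ) exponent \cite{KL,KHS}. Mendl and Spohn \cite{MS} attributed
this to the phase difference between neighboring sites, which is conserved except at rare
phase slips. They distinguished a high, a low and an ultra-low temperature regime.
Chatterjee, Kulkarni and Kundu \cite{CKK} then located these regimes numerically, using
the relation between energy and temperature, the frequency of slips, and the spreading of
perturbations. In these works the barrier for a slip is either fitted or estimated from a
single site. The anomalous transport is either simulated or derived from nonlinear
fluctuating hydrodynamics \cite{Spohn}, which predicts that the Green--Kubo coefficient of
sound grows as $t^{1/3}$.

Proofs of anomalous transport have so far needed an additional input. A lower bound of
order $t^{1/4}$, in the sense of Laplace transforms, is known for asymmetric exclusion
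\cite{LQSY} and for an oscillator chain with added noise \cite{BG}. Both proofs rely on
the stochastic part of the dynamics. For deterministic systems, Prosen \cite{Prosen}
bounded diffusion constants from below with quadratically extensive charges. Doyon
\cite{Doyon} applied this idea to bilinears of conserved densities (see also
Refs.~\cite{Medenjak,AD}). With a light cone as the only dynamical input, his bound is a
positive constant. He obtains superdiffusive exponents by assuming that dynamical
three-point functions cluster on the superdiffusive scale. Recent accounts still regard
rigorous results for deterministic anharmonic chains as largely unavailable \cite{KO}; see
Ref.~\cite{LLP} for the physical status of the problem.

Here we remove the dynamical assumption. Our findings are as follows.

(i) The activation energy of phase slips is the energy $\Delta$ of a discrete dark
soliton, for all values of the nonlinearity and the density. That a soliton sets the
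barrier is a familiar idea from Kramers-type theories of superflow decay \cite{LA,KD}. We
prove it for the Hamiltonian DNLS and show that it accounts for the value fitted in
Ref.~\cite{CKK}.

(ii) Our main result is that the low temperature regime is at least superdiffusive. The
Green--Kubo coefficients reach $t^{1/4-\varepsilon}$ by time $t$, throughout a window
that extends to nearly $e^{\Delta/2T}$. We use a bilinear charge, as in
Ref.~\cite{Doyon}. The new step is to bound the decay of this charge by the Green--Kubo
coefficients themselves, so that they cannot stay small. To our knowledge, this is the
first unconditional power-law bound of this kind for a deterministic non-integrable
lattice.

(iii) At ultra-low temperature the heat current does not decay. This is a short
perturbative estimate in the spirit of Ref.~\cite{Grava}, included to complete the picture.

Section~\ref{sec:model} introduces the model and the transport coefficients, and
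Sec.~\ref{sec:regimes} states the results. Phase slips are treated in
Sec.~\ref{sec:slips} and superdiffusion in Sec.~\ref{sec:super}. Section~\ref{sec:sum}
lists what remains open. The supporting estimates are proved in
Appendices~\ref{app:eq}--\ref{app:bal}.

\section{Model and observables}
\label{sec:model}

We consider the field $\psi_j=\sqrt{\rho_j}\,e^{\ii\nu_j}$, $j\in\mathbb Z$, with
\begin{equation}
H=\sum_j e_j,\qquad
e_j=|\psi_{j+1}-\psi_j|^2+\tfrac12\left[V(\rho_j)+V(\rho_{j+1})\right],\qquad
V(\rho)=\frac g2(\rho-\bar\rho)^2 .
\label{eq:H}
\end{equation}
The parameters $g>0$ and $\bar\rho>0$ are fixed. Up to a constant and the substitution
$\psi_j\to(-1)^j\psi_j$, this is the grand canonical Hamiltonian of Ref.~\cite{CKK}, with
$\bar\rho=(\mu+2)/g$. The dynamics is $\ii\dot\psi_j=\partial H/\partial\psi_j^*$, so that
$\dot\nu_j=-\partial H/\partial\rho_j$. The chemical potential affects it only through a
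rotation of the global phase, and all our observables are invariant under such rotations.

The brackets $\langle\cdot\rangle$ denote the infinite-volume Gibbs state at $T=1/\beta$,
semicolons denote cumulants, and $\|\cdot\|_p$ is the $L^p$ norm in this state. For fields
$a_j$, $b_j$, $c_j$ we write
\begin{equation}
\la a;b\ra=\sum_j\langle a_j;b_0\rangle,\qquad \|a\|^2=\la a;a\ra,\qquad
\la a;b;c\ra=\sum_{i,j}\langle a_i;b_j;c_0\rangle .
\end{equation}
The form $\la\cdot\,;\cdot\ra$ is nonnegative and invariant under time translations.
Gradients $F_j-F_{j+1}$ have norm zero. Throughout, $T$ is below a small threshold, and
$c$, $C$ are positive constants that do not depend on $T$.

Let $z_j=\psi_j^*\psi_{j+1}$. Mass and energy satisfy $\dot a_j=J^a_j-J^a_{j+1}$ with
\begin{equation}
J^\rho_j=2\,\mathrm{Im}\,z_{j-1},\qquad
J^e_j=-\mathrm{Re}\left[(\psi_{j+1}-\psi_{j-1})^*\dot\psi_j\right].
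\end{equation}
Since $H$ includes the chemical potential, $J^e$ is the heat current.

The phase difference is $\delta\nu_j=\mathrm{Arg}\,z_j\in(-\pi,\pi]$. It jumps by $2\pi$
when $z_j$ crosses the negative real axis, and this is a phase slip. We smooth the jump as
follows. Let $d(z)$ be the distance from $z$ to $(-\infty,0]$. Fix a smooth function
$\chi$ that equals $0$ on $[0,\frac12]$ and $1$ on $[1,\infty)$, and put
\begin{equation}
\eta_j=\chi\big(d(z_j)/T\big),\qquad r_j=\eta_j\,\delta\nu_j,\qquad
J^r_j=\eta_j\frac{\partial H}{\partial\rho_j}-T\frac{\partial\eta_j}{\partial\rho_j}.
\end{equation}
Outside the event $B_j=\{d(z_j)\le T\}$ we simply have $r_j=\delta\nu_j$ and
$J^r_j=-\dot\nu_j$. Therefore
\begin{equation}
\dot r_j=J^r_j-J^r_{j+1}+\sigma_j ,
\label{eq:r}
\end{equation}
where the source $\sigma_j$ vanishes outside $B_j\cup B_{j+1}$, and
$\langle\sigma_j\rangle=0$ by stationarity.

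We call a local observable \emph{regular} if it is locally Lipschitz, and if its value and
gradient are bounded by $C\beta^C$ times a fixed polynomial in the densities. All the
densities, currents and sources above, with $r_j$ in place of $\delta\nu_j$, are regular,
because $|z_j|\ge T/2$ wherever $\eta_j\neq0$.

To discuss transport beyond the Euler scale, we subtract from each current its orthogonal
projection onto $\rho$, $e$ and $r$. Under complex conjugation, $\rho$, $e$, $J^r$ are
even and $r$, $J^\rho$, $J^e$ are odd. The subtracted currents thus take the form
\begin{gather}
\hat J^\rho_j=J^\rho_j-u_\rho r_{j-1},\qquad \hat J^e_j=J^e_j-u_e r_{j-1},\qquad
\hat J^r_j=J^r_j-m_j,\nonumber\\
m_j=m_\rho(\rho_j-\langle\rho\rangle)+m_e(e_j-\langle e\rangle).
\label{eq:hat}
\end{gather}
With the time average $[a]_t=t^{-1}\int_0^ta(s)\,\dd s$, the Green--Kubo coefficients at
time $t$ are
\begin{equation}
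D_a(t)=\int_0^t\Big(1-\frac st\Big)\la\hat J^a(s);\hat J^a\ra\,\dd s
=\frac t2\big\|[\hat J^a]_t\big\|^2,\qquad D=D_\rho+D_e+D_r .
\label{eq:D}
\end{equation}
Normal transport corresponds to bounded $D(t)$. We also need the running maxima
\begin{equation}
\cD(t)=1+\sup_{s\le t}D(s),\qquad \cD_e(t)=1+\sup_{s\le t}D_e(s).
\end{equation}

Three equilibrium facts are proved in Appendix~\ref{app:eq}.

(E1) On an interval $I=[x,y]$ with $n$ bonds, the joint density of the $\rho_j$ and
$\delta\nu_j$ is at most $C_n\beta^{n+1/2}(\rho_x\rho_y)^{-1/4}e^{-\beta H_I}$. Here $H_I$
is the sum of the bond terms $|\psi_{j+1}-\psi_j|^2$ and site terms $V(\rho_j)$ in $I$. In
particular, $\rho_j-\bar\rho$ and $\delta\nu_j$ are $O(\sqrt T)$ in every $L^p$.

(E2) Observables $F$, $G$ on opposite sides of a gap of length $n$ satisfy
$|\langle F;G\rangle|\le Ce^{-cn}\|F\|_2\|G\|_2$. Cumulants of local observables decay
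exponentially, with prefactors given by products of $L^p$ norms. For a centered local
observable $a$,
\begin{equation}
\Big\|\sum_jw_ja_j\Big\|_p\le C_p\|w\|_{\ell^2}\|a_0\|_{p'},
\label{eq:mom}
\end{equation}
where $p'<\infty$ depends on $p$, and $p'=2$ if $p=2$.

(E3) The coefficients in Eq.~\eqref{eq:hat} are $O(\beta^C)$, and $\|\rho\|^2$ and
$\|r\|^2$ lie between $cT$ and $CT$.

\section{Dynamical regimes}
\label{sec:regimes}

By Rice's formula \cite{Rice}, the mean number of slips per bond and unit time is the
equilibrium flux
\begin{equation}
\Gamma=\big\langle\delta(\delta\nu_0-\pi)\,|\dot\nu_1-\dot\nu_0|\big\rangle ,
\label{eq:rice}
\end{equation}
where the phase difference is read on the circle. The relevant energy is
\begin{equation}
\Delta=\inf\{H(\psi):\ z_0\in(-\infty,0]\}.
\label{eq:Delta}
\end{equation}
Replacing $\psi_j$ by $-|\psi_j|$ for $j\le0$ and by $|\psi_j|$ for $j\ge1$ does not raise
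the energy of such a configuration. So $\Delta$ is the least energy of a real profile that
connects $-\sqrt{\bar\rho}$ to $\sqrt{\bar\rho}$, that is, of a discrete dark soliton.

\medskip\noindent\textbf{Theorem 1 (phase slips).}
\emph{We have $\Delta>0$ and $\lim_{T\to0}T\ln\Gamma=-\Delta$. For $g=\bar\rho=2$,
$6.19<\Delta<6.26$.}

\medskip\noindent\textbf{Theorem 2 (low temperature regime).}
\emph{Fix $0<\kappa<\Delta/2$ and $0<\varepsilon<1/4$. There are $T_0,c,A>0$ such that,
for $T\le T_0$ and $1\le L\le t\le e^{\kappa/T}$,}
\begin{equation}
\cD_e(t)\left[\frac Lt+\frac{t\,\cD(L)}{L^2}\right]\ge c\,T^At^{-\varepsilon},
\label{eq:master}
\end{equation}
\emph{and}
\begin{equation}
\sup_{s\le t}D(s)\ge t^{1/4-\varepsilon}\qquad\text{for }\ T^{-A}\le t\le e^{\kappa/T}.
\label{eq:main}
\end{equation}

\noindent\textbf{Proposition 3 (ultra-low temperature regime).}
\emph{We have $\|\hat J^e\|^2\ge cT^2$ and, for $t\le T^{-1/2}$,}
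\begin{equation}
D_e(t)=\tfrac t2\|\hat J^e\|^2\left[1+O\big((1+t)\sqrt T\big)\right].
\end{equation}

\begin{table}[h]
\begin{tabular}{|l|l|l|}
\hline
\textbf{Dynamical regime} & \textbf{Range} & \textbf{Proved property}\\ \hline
Ultra-low temperature & $t\ll T^{-1/2}$ & $D_e(t)$ grows linearly\\ \hline
Low temperature & $T^{-A}\le t\le e^{\kappa/T}$ &
$\sup_{s\le t}D(s)\ge t^{1/4-\varepsilon}$\\ \hline
Onset of the high temperature regime & $t\ge e^{(\Delta+\varepsilon)/T}$ &
mean number of slips per bond $\Gamma t\gg1$\\ \hline
\end{tabular}
\caption{The three ranges as $T\to0$. For a given long observation time $t$, they
correspond to $T\ll t^{-2}$, to $t^{-1/A}\le T\le\kappa/\ln t$, and to
$T\ge(\Delta+\varepsilon)/\ln t$.}
\end{table}

Theorem 2 has two further consequences. First, at the end of the window it gives
\begin{equation}
\liminf_{T\to0}\ T\ln\sup_{s>0}D(s)\ge\Delta/8 .
\end{equation}
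The growth therefore cannot be a transient whose size is a power of $1/T$.

Second, suppose that $\cD(s)\le C_Ts^\alpha$ for $1\le s\le e^{\kappa/T}$, with
$0\le\alpha\le1$ and $\ln C_T=o(1/T)$. Put $t=e^{\kappa/T}$ and $L=t^{2/(3-\alpha)}$ in
Eq.~\eqref{eq:master}, and let $T\to0$ and then $\varepsilon\to0$. This yields
$\alpha\ge(1-\alpha)/(3-\alpha)$, or
\begin{equation}
\alpha\ge2-\sqrt3\approx0.268 .
\end{equation}
The KPZ prediction is $\alpha=1/3$.

\section{Activation energy of phase slips}
\label{sec:slips}

We now prove Theorem 1. Let $\Delta_{n,\delta}\le\Delta$ be the minimum of $H_I$ on
$I=[-n,n+1]$ subject to $d(z_0)\le\delta$. The minimizers are bounded at each site. Along
any sequence $n\to\infty$, $\delta\to0$, a subsequence of them converges site by site to a
configuration with $d(z_0)=0$. By Fatou's lemma, its energy is at most the lower limit of
$\Delta_{n,\delta}$ along that subsequence. Hence $\Delta_{n,\delta}\to\Delta$ and the
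infimum in Eq.~\eqref{eq:Delta} is attained. It is positive because only uniform states
have $H=0$.

For the upper bound, insert (E1) in Eq.~\eqref{eq:rice} and use
$e^{-\beta H_I}\le e^{-(\beta-1)\Delta_{n,0}}e^{-H_I}$ on the surface $\delta\nu_0=\pi$.
The singularities $\rho_0^{-1/2}$ and $\rho_1^{-1/2}$ of the phase velocity are
integrable. This gives $\limsup T\ln\Gamma\le-\Delta_{n,0}$ for every $n\ge1$, and we let
$n\to\infty$.

The same estimate shows that $B_0$ has probability at most $Ce^{-\beta\Delta'}$ for every
$\Delta'<\Delta$. By H\"older's inequality, a regular observable that vanishes outside
$B_0\cup B_1$ is then exponentially small in every $L^p$. In particular,
\begin{equation}
\|\sigma_0\|_2\le Ce^{-\kappa/T}\qquad\text{for every }\kappa<\Delta/2 .
\label{eq:sigma}
\end{equation}

For the lower bound, choose a real profile with $z_0<0$, without zeros, and with energy
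below $\Delta+\delta$, which equals $\pm\sqrt{\bar\rho}$ outside $[-n+1,n]$ for some
$n\ge2$. Take a product neighborhood of it in the surface $\delta\nu_0=\pi$, independent
of $T$, on which the energy in $I$ is below $\Delta+2\delta$. We integrate the exact
density, Eq.~\eqref{eq:dens}, over this neighborhood. The two end densities contribute at
least $c\beta^{-1/2}$ by Eq.~\eqref{eq:philow}. The velocity $\dot\nu_1-\dot\nu_0$ is a
nonconstant analytic function of the other variables, so its modulus has a positive
integral. Thus $\liminf T\ln\Gamma\ge-\Delta-2\delta$, and $\delta$ is arbitrary.

It remains to evaluate $\Delta$ for $g=\bar\rho=2$, where $V=(|\psi|^2-2)^2$. The profile
\[
\ldots,\,-\sqrt2,\,-1.38,\,-1.07,\ 1.07,\ 1.38,\ \sqrt2,\ldots
\]
has energy below $6.26$. For a bound in the other direction, put $x=|\psi_0|$ and
$y=|\psi_1|$, and keep only the four central sites and the three bonds between them. For
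$u\ge0$,
\[
(u-x)^2+(u^2-2)^2\ge(u-x)^2+2(u-\sqrt2)^2\ge\tfrac23(x-\sqrt2)^2 .
\]
It follows that $H\ge(x+y)^2+h(x)+h(y)$, where
\begin{equation}
h(x)=x^4-\tfrac{10}3x^2-\tfrac{4\sqrt2}3x+\tfrac{16}3\ \ge\ \tfrac{16}3-kx,\qquad
k=2x_*^3+\tfrac{4\sqrt2}3<4.23 .
\end{equation}
Here $x_*^2=10/9$, and we used $x(x-x_*)^2(x+2x_*)\ge0$. Minimizing over $x+y$ gives
$\Delta\ge\frac{32}3-\frac{k^2}4>6.19$, which completes the proof.

These are the parameters simulated in Ref.~\cite{CKK}. The activation energy fitted there
in the low temperature regime is $6.34$, within $2.5\%$ of $\Delta$. The single-site
estimates $4\bar\rho$ and $g\bar\rho^2/2$ of Refs.~\cite{MS,CKK} give $8$ and $4$.

\section{Light cone, sound momentum and superdiffusion}
\label{sec:super}

This section proves Theorem 2. The idea is that the momentum carried by sound waves of
wavelength $L$ overlaps with the heat current, and can decay only through the subtracted
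currents or through slips. If $D$ were small, this momentum would live long, and $D_e$
would be large.

We fix $1\le L\le t\le e^{\kappa/T}$. The notation $X\lesssim Y$ means that for every
$\varepsilon>0$ we have $X\le C\beta^Ct^\varepsilon Y$, with $C$ independent of $T$, $t$,
$L$ and any intermediate time. For example, Eq.~\eqref{eq:sigma} gives
$\|\sigma_0\|_2\lesssim1/t$.

Let $\zeta$ be a smooth even function with $0\le\zeta\le1$, equal to $1$ on $[-1,1]$ and
to $0$ outside $[-2,2]$. We use the weights
\begin{equation}
w_j=\frac{\zeta(j/L)}{\big[\sum_i\zeta(i/L)^2\big]^{1/2}},\qquad f_j=w_j-w_{j-1},
\end{equation}
for which $\|w\|_{\ell^2}=1$ and $\|f\|_{\ell^2}\le C/L$.

\subsection{Light cone}

Appendix~\ref{app:lc} constructs the dynamics and proves the following bound. Let $a$ be
regular, and fix $\varepsilon>0$ and $p,p'<\infty$. For $\tau\ge1$, $|s|\le\tau$ and
$n\ge\tau^{1+\varepsilon}$, there is an observable $a^{(n)}(s)$ of the initial data in
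$|j|\le n+1$ such that
\begin{equation}
\|a_0(s)-a^{(n)}(s)\|_{p'}\le C\beta^Cn^{-p}.
\label{eq:lc}
\end{equation}
Taking $n\approx|j|/4$ and using (E2), we find for regular $a$ and $b$ that
\begin{equation}
|\langle a_j(s);b_0(s')\rangle|\le C\beta^C|j|^{-p}\qquad
\text{if }\ |s|,|s'|\le\tau,\quad |j|\ge4\tau^{1+\varepsilon}.
\label{eq:lc2}
\end{equation}

We need two consequences. For the first, let $Z_0$ be the integral, over a time at most
$L$, of a product of two sums of regular observables over $|i|\le4L$ with bounded
coefficients. Approximating each observable in the same way gives
$|\langle Z_j;Z_0\rangle|\le C\beta^CL^C|j|^{-p}$ for $|j|\ge Ct^\varepsilon L$. We bound
the remaining covariances by $\|Z_0\|_2^2$ and take $p$ large, to obtain
\begin{equation}
\|Z\|^2\lesssim L\,\|Z_0\|_2^2+t^{-2}.
\label{eq:Z}
\end{equation}

The second consequence is that the Green--Kubo coefficients, which refer to wave number
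zero, also control the currents at wave number $1/L$. For $a=\rho,e,r$,
\begin{equation}
\Big\|\int_0^s\sum_if_i\hat J^a_i(s')\,\dd s'\Big\|_2^2\lesssim\frac{\tau\,\cD(L)}{L^2}
\qquad\text{if }\ 0\le s\le\tau,\quad1\le\tau\le L .
\label{eq:key}
\end{equation}
This is proved in Appendix~\ref{app:k} by a recursion over scales.

\subsection{An almost conserved sound momentum}

The field $m$ of Eq.~\eqref{eq:hat} is exactly conserved, with current
$J^m=m_\rho J^\rho+m_eJ^e$. Put $v=m_\rho u_\rho+m_eu_e$ and
$\hat J^m=m_\rho\hat J^\rho+m_e\hat J^e$. The smoothed fields $M_j=\sum_iw_im_{j+i}$ and
$R_j=\sum_iw_ir_{j+i}$ obey a forced wave equation,
\begin{equation}
\dot M_j=v(R_{j-1}-R_j)+X_j,\qquad \dot R_j=M_j-M_{j+1}+Y_j+\Xi_j,
\end{equation}
where
\[
X_j=\sum_if_i\hat J^m_{j+i},\qquad Y_j=\sum_if_i\hat J^r_{j+i},\qquad
\Xi_j=\sum_iw_i\sigma_{j+i}.
\]
Writing $\bar R_j=(R_j+R_{j-1})/2$, and likewise $\bar Y_j$ and $\bar\Xi_j$, we define the
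sound momentum density
\begin{equation}
q_j=M_j\bar R_j .
\end{equation}
A direct calculation gives
\begin{equation}
\dot q_j=F_j-F_{j+1}+X_j\bar R_j+M_j\bar Y_j+M_j\bar\Xi_j,\qquad
F_j=\tfrac12\left(vR_{j-1}^2+M_{j-1}M_j\right).
\end{equation}
Up to a gradient, $q(s)-q$ is therefore equal to
$Z=\int_0^s(X\bar R+M\bar Y+M\bar\Xi)\,\dd s'$.

All three currents have mean zero. For $J^\rho$ and $J^e$ this follows from parity, and
for $J^r$ from Eq.~\eqref{eq:ibp} below. Equation~\eqref{eq:mom} then shows that, in every
$L^p$,
\begin{equation}
M_0,\ R_0,\ \Xi_0\ \lesssim1,\qquad X_0,\ Y_0,\ \dot M_0,\ \dot R_0-\Xi_0\ \lesssim1/L .
\end{equation}
It also gives $\|\Xi_0\|_2\lesssim1/t$. To handle products we use H\"older's inequality in
the form
\[
\|GG'\|_2\le\|G\|_2^{1-\theta}\|G\|_4^\theta\|G'\|_{4/\theta}
\]
with small $\theta$. It implies that if $\|G\|_2\lesssim\gamma$ with $\gamma\ge1/t$, and
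if $G$ and $G'$ are $\lesssim1$ in every $L^p$, then $\|GG'\|_2\lesssim\gamma$.

Let $0\le s\le\tau$ and $1\le\tau\le L$, and put $\gamma=\sqrt{\tau\cD(L)}/L$. The
integral $I(s)=\int_0^sX_0\,\dd s'$ is $\lesssim1$ in every $L^p$, and
$\|I(s)\|_2\lesssim\gamma$ by Eq.~\eqref{eq:key}. We integrate by parts,
\begin{equation}
\int_0^sX_0\bar R_0\,\dd s'=I(s)\bar R_0(s)
-\int_0^sI\,\Big(\frac{\dd\bar R_0}{\dd s'}-\bar\Xi_0\Big)\dd s'
-\int_0^sI\,\bar\Xi_0\,\dd s'.
\end{equation}
In $L^2$, the three terms are $\lesssim\gamma$, $\gamma\tau/L$ and $\tau/t$. The integral
of $M_0\bar Y_0$ is treated in the same way, and that of $M_0\bar\Xi_0$ is
$\lesssim\tau/t$. Hence $\|Z_0\|_2\lesssim\gamma+\tau/t$, and Eq.~\eqref{eq:Z} yields
\begin{equation}
\|q(s)-q\|\lesssim\sqrt{\tau\cD(L)/L}+\sqrt L\,\tau/t .
\end{equation}

For $L<\tau\le t$, we split $[0,s]$ into at most $\lceil\tau/L\rceil$ intervals of length
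at most $L$. Stationarity and the triangle inequality then give the bound
$(\tau/L)\sqrt{\cD(L)}+\sqrt L\,\tau/t$. Also, $\|q\|\lesssim\sqrt L$ by (E2). We can
summarize these estimates as
\begin{equation}
\|q(s)-q\|\lesssim\sqrt\tau\,\Theta,\qquad\|q\|\lesssim\sqrt t\,\Theta,\qquad
\Theta^2=\frac Lt+\frac{t\,\cD(L)}{L^2},
\label{eq:q}
\end{equation}
valid for $0\le s\le\tau$ and $1\le\tau\le t$.

\subsection{Overlap with the heat current}

We write $\simeq$ for equality up to $O(e^{-c\beta})$. By (E2) and Sec.~\ref{sec:slips},
any cumulant sum that contains a regular observable supported in $B_0\cup B_1$ is
$\simeq0$. Examples are $\sigma_0$, $1-\eta_0$ and $J^r_0-\omega_0$, where
$\omega_0=\eta_0\,\partial H/\partial\rho_0$.

Since $\eta_0$ vanishes near $\rho_0=0$, integration by parts in $\rho_0$ gives
\begin{equation}
\langle G\,J^r_0\rangle=T\Big\langle\eta_0\frac{\partial G}{\partial\rho_0}\Big\rangle
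\label{eq:ibp}
\end{equation}
for every local polynomial $G$. The choice $G=1$ gives $\langle J^r\rangle=0$. Next we take
for $G$ the centered sum of $\rho_j$ over a long interval, then that of $e_j$, and then the
product of the centered sums of $e_j$ and $m_j$. Letting the interval grow, we get
\begin{gather}
\la\rho;J^r\ra=T\langle\eta\rangle\simeq T,\qquad
\la e;J^r\ra=T\langle\omega\rangle\simeq0,\nonumber\\
\la e;m;J^r\ra=T\left[\la m;\omega\ra+m_\rho\la e;\eta\ra+m_e\la e;\omega\ra\right]
\simeq T\|m\|^2 .
\end{gather}
The last step uses $\la m;J^r\ra=\|m\|^2$, which holds because $m$ is the projection of
$J^r$. For the same reason $\la\rho;m\ra\simeq T$, and so $\|m\|^2\ge cT$ by (E3) and the
Cauchy--Schwarz inequality.

The cumulants $\langle e_x;r_0\rangle$ and $\langle e_x;r_0;m_y\rangle$ do not depend on
time. We differentiate them, insert the continuity equations, multiply by $x$, and sum
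over $x$ and $y$. The term with $\dot m_y$ telescopes to zero, and the terms with
$\sigma_0$ are $\simeq0$. What remains is
\begin{equation}
\la J^e;r\ra\simeq\la e;J^r\ra\simeq0,\qquad
\la J^e;m;r\ra\simeq\la e;m;J^r\ra .
\end{equation}
Thus $u_e\simeq0$ and
\begin{equation}
\la\hat J^e;m;r\ra\simeq T\|m\|^2\ge cT^2 .
\label{eq:G}
\end{equation}
This agrees with the coupling computed in Ref.~\cite{MS} for a modified chain in which
slips are forbidden.

Finally, $\la\hat J^e;q\ra$ is the sum of the cumulants
$\langle\hat J^e_0;m_x;r_y\rangle$ with the weights
\[
\tfrac12\sum_jw_{x-j}(w_{y-j}+w_{y-j+1})=1+O\big((1+|x-y|)/L\big).
\]
The cumulants decay exponentially, so
\begin{equation}
\big|\la\hat J^e;q\ra-\la\hat J^e;m;r\ra\big|\lesssim1/L\le\Theta .
\label{eq:overlap}
\end{equation}

\subsection{Lower bound on the Green--Kubo coefficients}

The bound of Mazur \cite{Mazur} requires an exactly conserved charge. Since $q$ decays
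slowly, we compare time averages on successive scales instead. Write $J=\hat J^e$ and
$t=2^n\tau_0$ with $1\le\tau_0<2$. The average $[J]_{2\tau}$ is the mean of $[J]_\tau$ and
its translate by the time $\tau$. Stationarity therefore gives the identity
\begin{equation}
\la J;q\ra=\la[J]_t;q\ra
+\frac12\sum_{\tau=\tau_0,2\tau_0,\ldots,t/2}\la[J]_\tau;q-q(-\tau)\ra
+\frac1{\tau_0}\int_0^{\tau_0}\la J;q-q(-s)\ra\,\dd s .
\end{equation}
By Eq.~\eqref{eq:D}, $\|[J]_\tau\|^2\le2\cD_e(t)/\tau$. Moreover $\|J\|\lesssim1$ and
$\|q-q(-s)\|=\|q(s)-q\|$. By Eq.~\eqref{eq:q}, each of the $O(1+\ln t)$ terms on the right
is thus $\lesssim\sqrt{\cD_e(t)}\,\Theta$. Together with Eqs.~\eqref{eq:G} and
\eqref{eq:overlap}, this shows that $1\lesssim\cD_e(t)\,\Theta^2$, which is
Eq.~\eqref{eq:master}.

If $\cD(t)\le t$, we choose $L=[t^2\cD(t)]^{1/3}$, which lies in $[1,t]$, and find
\begin{equation}
t\lesssim\cD_e(t)^3\,\cD(t)\le\cD(t)^4 .
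\end{equation}
If $\cD(t)>t$, the same inequalities are obvious. For $t\ge T^{-A}$ with $A$ large, the
constant and the power of $\beta$ can be absorbed in $t^\varepsilon$. This proves
Eq.~\eqref{eq:main} and completes the proof of Theorem 2.

\subsection{Chains without slips}

The upper limit on $t$ entered only through the source $\sigma$. It disappears for a
Fermi--Pasta--Ulam--Tsingou chain. Let $\rho_j\in\mathbb R$ be the stretch of bond $j$,
let $-r_j$ be the momentum of the particle at its right end, and let
$e_j=r_j^2/2+U(\rho_j)$. Here $U$ is a polynomial of even degree, at least two, with
positive leading coefficient, and it includes the pressure term. The currents are
\[
J^\rho_j=r_{j-1},\qquad J^r_j=U'(\rho_j),\qquad J^e_j=r_{j-1}U'(\rho_j).
\]
Equations~\eqref{eq:r} and \eqref{eq:ibp} hold with $\sigma=0$ and $\eta=1$, and momentum
reversal replaces complex conjugation.

At any fixed $T>0$ the Gibbs state is a product measure with finite moments. This gives
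(E2) and finite coefficients in Eq.~\eqref{eq:hat}. Appendix~\ref{app:lc} applies to the
flows with the outer particles pinned, with $h$ a bound on
$1+|\rho_j|+|r_j|+|U''(\rho_j)|$. All the relations $\simeq$ become equalities, and the
rest of the proof is unchanged, with constants that depend on $T$. Hence, for every $T>0$
and $\varepsilon>0$,
\begin{equation}
\sup_{s\le t}\,[D_e(s)+D_r(s)]\ge t^{1/4-\varepsilon}\qquad
\text{for all sufficiently large }t .
\end{equation}
In these chains, the Green--Kubo integrals for thermal conductivity and viscosity cannot
both be finite.

\section{Summary}
\label{sec:sum}

We have given a proof of the anomalous low temperature regime of the DNLS, which had been
inferred from simulations and from fluctuating hydrodynamics. A single energy, that of the
discrete dark soliton, determines the rate of phase slips and guarantees an exponentially
long time window. Within this window the Green--Kubo coefficients reach
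$t^{1/4-\varepsilon}$, and no power law with exponent below $2-\sqrt3$ and a
subexponential prefactor can bound them. The only dynamical input is a nearly linear light
cone.

Several questions remain open. Our bound concerns the running maximum of the sum of three
coefficients. For the heat current alone we have only the trade-off in
Eq.~\eqref{eq:master}. We prove no upper bound on $D$, so neither the KPZ exponent nor
diffusion at high temperature is established. The window ends near $\Gamma^{-1/2}$,
whereas one expects the regime to last until about $\Gamma^{-1}$. We have not estimated
$T_0$ and $A$, and we make no claim about the Lyapunov exponents measured in
Ref.~\cite{CKK}. A natural next step is to improve on the triangle inequality used for
$\tau>L$ in Eq.~\eqref{eq:q}. If the successive changes of $q$ added in quadrature, the
same argument would give the exponent $1/3$.

\appendix

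\section{Equilibrium estimates}
\label{app:eq}

The transfer operator on $L^2(\mathbb C)$ has the kernel $(\beta/\pi)e^{-\beta e_0}$. It is
positive semidefinite and has norm at most one, because it is a normalized Gaussian
convolution multiplied on both sides by $e^{-\beta V/2}$. On radial functions it acts in
$L^2(\dd\rho)$ with the kernel
\[
K(\rho_0,\rho_1)=\frac\beta{2\pi}\int_{-\pi}^\pi e^{-\beta e_0}\,\dd(\delta\nu_0).
\]
Let $\lambda_0>\lambda_1\ge\dots\ge0$ be the eigenvalues of $K$, and let $\varphi>0$ be its
normalized top eigenfunction. The Gibbs state is the Markov chain whose density on
$[x,y]$, with $n=y-x$, is
\begin{equation}
\varphi(\rho_x)\,\varphi(\rho_y)\Big(\frac\beta{2\pi\lambda_0}\Big)^n
\exp\Big(-\beta\sum_{j=x}^{y-1}e_j\Big).
\label{eq:dens}
\end{equation}
Given the densities, the $\delta\nu_j$ are independent and symmetric.

\begin{enumerate}
\item \emph{Uniform gap.} The integrand of $\mathrm{Tr}\,K^n$ has a single nondegenerate
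maximum, at $\rho_j=\bar\rho$ and $\delta\nu_j=0$. Define $\vartheta\in(0,1)$ by
$\vartheta+\vartheta^{-1}=2+2g\bar\rho$. For each $n\ge1$, Laplace's method gives
\[
\lim_{T\to0}\mathrm{Tr}\,K^n=\prod_{l=1}^n\Big(2+2g\bar\rho-2\cos\frac{2\pi l}n\Big)^{-1/2}
=\frac{\vartheta^{n/2}}{1-\vartheta^n}=\sum_{i\ge0}\vartheta^{n(i+1/2)} .
\]
All moments of the measure $\sum_i\lambda_i\delta_{\lambda_i}$ on $[0,1]$ therefore
converge, and the measure converges weakly. It follows that
$\lambda_0\to\vartheta^{1/2}$ and $\lambda_1\to\vartheta^{3/2}$.

\item \emph{Proof of (E1).} Since $K$ is positive semidefinite,
$\lambda_0\varphi(\rho)^2\le K(\rho,\rho)\le C(\beta/\rho)^{1/2}e^{-\beta V(\rho)}$.
Inserting this in Eq.~\eqref{eq:dens} gives the density bound, and Laplace's method gives
the moments. The bound also shows that the variables $(\rho_j-\bar\rho)/\sqrt T$ and
$\delta\nu_j/\sqrt T$ have a joint density that is bounded on bounded sets, uniformly in
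$T$. Further, $\varphi^2$ concentrates at $\bar\rho$, where $\varphi\le C\beta^{1/4}$.
Hence, for each small $\delta>0$ and all sufficiently small $T$,
\begin{equation}
\int_{|\rho-\bar\rho|<\delta}\varphi\,\dd\rho\ge c\beta^{-1/4}.
\label{eq:philow}
\end{equation}

\item \emph{Proof of (E2).} Condition $F$ and $G$ on the fields at the two ends of the
gap. By phase invariance, the conditional expectations are radial. Thus
$|\langle F;G\rangle|\le(\lambda_1/\lambda_0)^n\|F\|_2\|G\|_2$. A joint cumulant vanishes
if its arguments split into two independent groups. It is therefore a finite sum of terms
that each contain a covariance across the largest gap, and it decays exponentially in the
diameter. For $l\ge2$, H\"older's inequality now bounds the $l$th cumulant of
$\sum_jw_ja_j$ by $C\|w\|_{\ell^l}^l\|a_0\|_{2l}^l\le C\|w\|_{\ell^2}^l\|a_0\|_{2l}^l$.
This gives Eq.~\eqref{eq:mom} for even $p$, and hence for all $p$. For $p=2$ the covariance
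bound suffices.

\item \emph{Proof of (E3).} The upper bounds on $\|\rho\|$ and $\|r\|$ follow from (E1) and
(E2). Conditional independence gives $\|r\|^2=\langle r_0^2\rangle$, and $K\ge0$ gives
$\|\rho\|^2\ge\langle\rho_0;\rho_0\rangle$. Both are at least $cT$, because the rescaled
variables have bounded densities. Next, if $\rho_0$ and $\rho_1$ are near $\bar\rho$, the
conditional variance of $e_0$ given all densities is at least $cT^2$, by Laplace's method
in $\delta\nu_0$. Conditioning on the densities thus yields $\|m\|^2\ge cT^2m_e^2$. We also
have $|m_\rho|\,\|\rho\|\le\|m\|+|m_e|\,\|e\|$ and $\|m\|\le\|J^r\|\le C\beta^C$. This
bounds $m_e$ and $m_\rho$. Finally, $|u_a|\le\|J^a\|/\|r\|$ for $a=\rho,e$.
\end{enumerate}

\section{Construction of the dynamics and the light cone}
\label{app:lc}

We follow the standard method for anharmonic lattices \cite{MPPT,Butta}; see also
Ref.~\cite{Vuoksenmaa} for the infinite DNLS. Let the sites in a finite interval evolve
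under $H$ while all others are frozen. This flow conserves energy and phase-space volume,
so it preserves the Gibbs state. Consider two such flows $\psi$ and $\psi'$ with the same
initial data, both of which move all sites with $|j|\le n$.

For either flow, stationarity and the inequality
\[
\sup_{|s|\le\tau}\rho_j(s)^p\le\rho_j(0)^p+\int_{-\tau}^\tau p\rho_j^{p-1}|\dot\rho_j|\,\dd s
\]
show that the supremum has mean at most $C_p\tau$ for $\tau\ge1$. Let $h\ge1$. Outside an
event of probability $C_pn\tau h^{-p}$, both flows then satisfy $\rho_j(s)\le h$ for
$|j|\le n+1$ and $|s|\le\tau$. In that case the differences $d_j=|\psi_j-\psi_j'|$ obey
$d_j\le2\sqrt h$ and
\[
d_j(s)\le C_1h\,\Big|\int_0^s\max_{|i-j|\le1}d_i(s')\,\dd s'\Big|,\qquad|j|\le n .
\]
Iterating $l=\lfloor n/2\rfloor$ times gives $d_j\le2\sqrt h\,(C_1h\tau)^l/l!$ for
$|j|\le n/2$.

Choose $h=l/(e^2C_1\tau)$, so that $d_j\le2\sqrt h\,e^{-l}$. If
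$n\ge\tau^{1+\varepsilon}$, then $h\ge cn^{\varepsilon/(1+\varepsilon)}$. Both the bound on
$d_j$ and the exceptional probability thus decay faster than any power of $n$. On the
exceptional event we use H\"older's inequality and the moment bounds. Hence
$\sup_{|s|\le\tau}d_j(s)=O(n^{-p})$ in every $L^{p'}$, for every $p$. Bounded values of $n$
are absorbed in the constant.

The finite flows therefore converge to a solution of the infinite DNLS. The limit does not
depend on the choice of intervals, and it is stationary in space and time.
Equation~\eqref{eq:lc} follows from the regularity of $a$, if we evaluate $a^{(n)}(s)$ on
the flow that moves the sites $|j|\le n$.

\section{Current fluctuations at nonzero wave number}
\label{app:k}

Here we prove Eq.~\eqref{eq:key}. For a function $S$ on $[-\pi,\pi]$ and $\ell\ge1$, let
\[
W_\ell[S]=\int_{-\pi}^\pi\frac{\ell\,S(k)}{(1+\ell^2k^2)^2}\,\dd k .
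\]

\begin{enumerate}
\item \emph{A polynomial inequality.} Let $P\ge0$ be an even trigonometric polynomial of
degree at most $N$, where $N\ge1$. We claim that, for $\ell\ge N$,
\begin{equation}
W_\ell[P]\le2P(0)+C_0(N/\ell)^2\,W_N[P],
\label{eq:poly}
\end{equation}
with an absolute constant $C_0$. Indeed, $-P''$ is the convolution of $P$ with
$(2\pi)^{-1}\sum_jj^2\zeta(j/N)e^{\ii kj}$. Four summations by parts bound this kernel by
$CN^3(1+N|k|)^{-4}$. Hence $|P''(k)|\le CN^2W_N[P]$ for $|k|\le1/N$. Since $P'(0)=0$, we
get $P(k)\le P(0)+CN^2k^2W_N[P]$ in this range, whose contribution to $W_\ell[P]$
therefore satisfies Eq.~\eqref{eq:poly}. For $|k|>1/N$, the weight in $W_\ell$ is at most
$4(N/\ell)^3$ times the weight in $W_N$. This proves the claim.

\item \emph{Structure factors.} Let $J=\hat J^a$ and
$S_\tau(k)=\sum_j\langle[J_j]_\tau;[J_0]_\tau\rangle e^{\ii kj}$. This function is
continuous, even and nonnegative, and $\tau S_\tau(0)=2D_a(\tau)$. Averaging time
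translates cannot increase the variance of any linear combination of the $[J_j]_\tau$.
Therefore $S_{b\tau}\le S_\tau$ pointwise for every positive integer $b$. Likewise,
$S_\tau$ is bounded by the static structure factor, which is at most $C\beta^C$.

\item \emph{Truncation.} Fix $\varepsilon>0$ and put $\Lambda=4t^\varepsilon$. For
$1\le\tau\le t$, Eq.~\eqref{eq:lc2} shows that the Fourier coefficients of $S_\tau$ with
$|j|>\Lambda\tau$ have total modulus at most $\delta=C\beta^Ct^{-2}$. Removing them and
adding $\delta$ gives a polynomial $P$ with $S_\tau\le P\le S_\tau+2\delta$. With
$y(\tau)=\tau W_{\Lambda\tau}[S_\tau]$, Eq.~\eqref{eq:poly} becomes
\begin{equation}
\tau W_\ell[S_\tau]\le4D_a(\tau)+C_0(\Lambda\tau/\ell)^2\,y(\tau)+C\beta^C,
\qquad\ell\ge\Lambda\tau .
\label{eq:step}
\end{equation}

\item \emph{Recursion.} Choose an integer $b\ge\max(2,2C_0)$ and set $\ell=b\Lambda\tau$.
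Since $S_{b\tau}\le S_\tau$,
\[
y(b\tau)\le\tfrac12y(\tau)+4bD_a(\tau)+C\beta^C .
\]
For $1\le\tau\le b$ we have $y(\tau)\le C\beta^C$. Iteration gives
$y(\tau)\le C\beta^C\cD(\tau)$ for all $1\le\tau\le t$.

\item \emph{Conclusion.} Let $1\le s\le L$. If $L\ge\Lambda s$, we use
Eq.~\eqref{eq:step} with $\ell=L$. If $L<\Lambda s$, we compare the weights directly to get
$W_L[S_s]\le\Lambda^3W_{\Lambda s}[S_s]$. In both cases $sW_L[S_s]\lesssim\cD(L)$. This
also holds for $s<1$, by the static bound. Summation by parts shows that
$|\sum_jf_je^{\ii kj}|^2\le CL^{-1}(1+L^2k^2)^{-2}$. The left side of Eq.~\eqref{eq:key} is
therefore at most $Cs^2L^{-2}W_L[S_s]\lesssim s\,\cD(L)/L^2$, as required.
\end{enumerate}

\section{Ballistic heat transport at ultra-low temperature}
\label{app:bal}

We prove Proposition 3. Put $n_j=\rho_j-\bar\rho$, $\Omega=g-\nabla^2/(2\bar\rho)$ and
$Q=g\bar\rho-\nabla^2$, where $\nabla^2$ is the lattice Laplacian. By (E1), we may expand
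around the ground state with errors measured in any $L^p$:
\begin{gather*}
\dot n_j=2\bar\rho(r_{j-1}-r_j)+O(T),\qquad
\dot r_j=(\Omega n)_j-(\Omega n)_{j+1}+O(T),\\
J^e_j=\tfrac12(n_{j+1}-n_{j-1})(r_j-r_{j-1})+\bar\rho\,(r_j+r_{j-1})(\Omega n)_j
+O(T^{3/2}).
\end{gather*}
The quadratic part of $J^e_j$ differs by a gradient from $\pi_j=(r_j+r_{j-1})(Qn)_j$. The
quadratic part of $\dot\pi_j$ is
\[
\left[(\Omega n)_{j-1}-(\Omega n)_{j+1}\right](Qn)_j
+2\bar\rho\,(r_j+r_{j-1})\left[(Qr)_{j-1}-(Qr)_j\right].
\]
Its lattice sum vanishes identically, because $\Omega$ and $Q$ are symmetric convolutions.
It is therefore a gradient. Using (E2) and $u_e\simeq0$, we obtain
\[
\|\hat J^e(s)-\pi\|\le\|\hat J^e-\pi\|+s\|\dot\pi\|\le C(1+s)T^{3/2}.
\]
By conditional independence, $\|\pi\|^2=\langle r_0^2[(Qn)_0+(Qn)_1]^2\rangle$. This is at
least $cT^2$, since the rescaled variables have a bounded joint density. Averaging over
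$0\le s\le t$ and inserting the result in Eq.~\eqref{eq:D} proves the proposition.

\begin{thebibliography}{99}
\bibitem{Kevrekidis} P. G. Kevrekidis, K. \O. Rasmussen and A. R. Bishop,
Int. J. Mod. Phys. B {\bf 15}, 2833 (2001).
\bibitem{Rasmussen} K. \O. Rasmussen, T. Cretegny, P. G. Kevrekidis and
N. Gr\o nbech-Jensen, Phys. Rev. Lett. {\bf 84}, 3740 (2000).
\bibitem{Iubini} S. Iubini, S. Lepri and A. Politi, Phys. Rev. E {\bf 86}, 011108 (2012).
\bibitem{KL} M. Kulkarni and A. Lamacraft, Phys. Rev. A {\bf 88}, 021603 (2013).
\bibitem{KHS} M. Kulkarni, D. A. Huse and H. Spohn, Phys. Rev. A {\bf 92}, 043612 (2015).
\bibitem{MS} C. B. Mendl and H. Spohn, J. Stat. Mech. P08028 (2015).
\bibitem{CKK} A. K. Chatterjee, M. Kulkarni and A. Kundu, arXiv:2106.01267 (2021).
\bibitem{Spohn} H. Spohn, J. Stat. Phys. {\bf 154}, 1191 (2014).
\bibitem{LQSY} C. Landim, J. Quastel, M. Salmhofer and H.-T. Yau,
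Commun. Math. Phys. {\bf 244}, 455 (2004).
\bibitem{BG} C. Bernardin and P. Gon\c{c}alves, Commun. Math. Phys. {\bf 325}, 291 (2014).
\bibitem{Prosen} T. Prosen, Phys. Rev. E {\bf 89}, 012142 (2014).
\bibitem{Doyon} B. Doyon, J. Stat. Phys. {\bf 186}, 25 (2022); arXiv:1912.01551.
\bibitem{Medenjak} M. Medenjak, J. De Nardis and T. Yoshimura,
SciPost Phys. {\bf 9}, 075 (2020).
\bibitem{AD} D. Ampelogiannis and B. Doyon, arXiv:2501.07749 (2025).
\bibitem{KO} T. Komorowski and S. Olla, arXiv:2607.13229 (2026).
\bibitem{LLP} S. Lepri, R. Livi and A. Politi, arXiv:2602.15512 (2026).
\bibitem{LA} J. S. Langer and V. Ambegaokar, Phys. Rev. {\bf 164}, 498 (1967).
\bibitem{KD} M. Kunimi and I. Danshita, arXiv:1610.08982 (2016).
\bibitem{Grava} T. Grava, A. Maspero, G. Mazzuca and A. Ponno,
Commun. Math. Phys. {\bf 380}, 811 (2020).
\bibitem{Rice} S. O. Rice, Bell Syst. Tech. J. {\bf 24}, 46 (1945).
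\bibitem{Mazur} P. Mazur, Physica {\bf 43}, 533 (1969).
\bibitem{MPPT} C. Marchioro, A. Pellegrinotti, M. Pulvirenti and L. Triolo,
J. Stat. Phys. {\bf 19}, 499 (1978).
\bibitem{Butta} P. Butt\`a, E. Caglioti, S. Di Ruzza and C. Marchioro,
J. Stat. Phys. {\bf 127}, 313 (2007).
\bibitem{Vuoksenmaa} A. Vuoksenmaa, arXiv:2303.06325 (2023).
\end{thebibliography}

\end{document}
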